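# THE FIRST RANDOM TERM IN THE PARABOLIC ANDERSON MODEL WITH BOUNDED AND ALMOST BOUNDED POTENTIALS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $U(t)$ be the total mass of the solution of $\partial_tu=\Delta u+\xi u$ on $\mathbb Z^d$ with an i.i.d. potential $\xi$ and a unit initial mass at the origin. Limit laws for $\log U(t)$ are known for Pareto, Weibull and double exponential tails, where the mass occupies an island of bounded size. We treat the two remaining universality classes, the bounded and the almost bounded potentials, in which the islands grow. We show that the first random term of $\log U(t)$ has a Gumbel law, and we find its order and its almost sure envelopes. We also obtain the scaling limit of the location of the mass and an explicit ageing law. For bounded potentials in $d\ge2$ we assume only that the logarithm of the tail is regularly varying. No density is needed, and uniform and Bernoulli potentials are included. The main tool is a ratio limit theorem for Lifshitz tails.

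## 1. Introduction

### 1.1. Motivation and background

The parabolic Anderson model is the Cauchy problem
$$\partial_tu(t,x)=\Delta u(t,x)+\xi(x)u(t,x),\qquad u(0,x)=\mathbf 1_0(x),\qquad x\in\mathbb Z^d,$$
where $\Delta f(x)=\sum_{y\sim x}[f(y)-f(x)]$ and the $\xi(x)$ are i.i.d. under $\mathbf P$. If $X$ is the random walk with generator $\Delta$, its nonnegative solution is $u(t,x)=\mathbb E_0[\exp\{\int_0^t\xi(X_s)ds\};X_t=x]$; see [9]. Put
$$U(t)=\sum_xu(t,x),\qquad L_t=\frac1t\log U(t).$$

Van der Hofstad, Mörters and Sidorova [12] set out to find the first genuinely random term in the expansion of $L_t$. They obtained a Fréchet law for Pareto tails and a Gumbel law for stretched exponential tails. The size of this term decides how far the mass travels and how often it moves. Their analysis was followed by localisation and ageing theorems for Pareto [14, 15], Weibull [18, 8] and double exponential tails [4, 5]. Finer Pareto asymptotics appear in [17].

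In all these cases the relevant islands of the potential have bounded size. In two of the four universality classes of [11] their size diverges, and to our knowledge no limit law for $L_t$ has been published there. These are the *almost bounded* and the *bounded* potentials, which are left open in [5]. Their leading asymptotics were found in [11] and [3]. Sznitman's theory of Poissonian obstacles [20] gives bounds on the fluctuations in a continuum analogue. Ding and Xu [7] proved localisation among hard Bernoulli obstacles, and asked for the order of the localisation distance and the limit law of the principal eigenvalues. The edge statistics of [10] do not cover the Laplacian in $d\ge2$.

The obstacle is that a large island involves many potential values, and its eigenvalue has to be controlled far more precisely than large deviation theory allows. We obtain this control and find the following picture.

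- In both classes the first random term of $L_t$ is Gumbel. This holds even for uniform potentials, whose maxima have a Weibull limit, and for Bernoulli potentials, whose maxima have no nondegenerate limit.
- For bounded potentials, the location of the mass has a limiting density governed by the quenched Lyapunov norm. In the unbounded case this norm is replaced by the 1-norm.
- The ageing law depends only on the dimension.

### 1.2. Main results

Write $\xi(x)=q(Y_x)$, where $q$ is nondecreasing and the $Y_x$ are independent standard exponential variables. We always assume one of the following.

**(A)** $d\ge1$, and $\xi(0)$ is bounded below but not above. The function $q$ is $C^1$ near infinity, and $\sigma(y)=yq'(y)$ is a positive, regularly varying function of $\log y$.

**(B)** $d\ge2$, and $\xi(0)$ is bounded and nonconstant with essential supremum $0$. The function $T(x)=-\log\mathbf P(\xi(0)>-1/x)$ is regularly varying at infinity with index $\beta\ge0$. We put $\kappa=d/2+\beta$.

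Class (A) contains the tails $\exp\{-e^{x^\chi}\}$ for every $\chi>0$, and iterated exponential tails. The case $\sigma\to0$ is almost bounded, and $\chi<1$ lies between the settings of [8] and [5]. Class (B) is the class of [3], restricted to potentials bounded below.

Let $\mathcal N(E)$ be the integrated density of states of $H=\Delta+\xi$ *above* $E$, that is, the limiting number of eigenvalues in $[E,\infty)$ per site. It is continuous [6]. Put $J(E)=-\log\mathcal N(E)$, and let $a(r)$ be the largest solution of $\mathcal N(a(r))=r^{-d}$.

Under (B), let $\tau_y$ be the hitting time of $y$, and for $\mu\ge0$ put
$$\varrho_\mu(x,y)=-\log\mathbb E_x\Big[\exp\int_0^{\tau_y}(\xi(X_s)-\mu)\,ds;\ \tau_y<\infty\Big].$$
Zerner [22] showed that $\varrho_\mu$ satisfies the triangle inequality and that, almost surely,
$$\varrho_\mu(0,x)=\alpha_\mu(x)+o(|x|),\tag{1.1}$$
where the Lyapunov norm $\alpha_\mu$ is given on $\mathbb Z^d$ by $\alpha_\mu(x)=\inf_n\mathbf E\varrho_\mu(0,nx)/n$. Here and below $|\cdot|$ is the 1-norm. Define
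$$\begin{array}{llll}\text{under (A):}&\theta(E)=J(E)/\sigma(J(E)),&b_t=\log a(t),&\alpha=|\cdot|,\\[2pt] \text{under (B):}&\theta(E)=\kappa J(E)/|E|,&b_t=1,&\alpha=\alpha_0,\end{array}$$
and in both cases
$$d_t=1/\theta(a(t)),\qquad r_t=td_t/b_t,\qquad a_t=a(r_t).$$

**Theorem 1.1** (Weak asymptotics). *For every $y\in\mathbb R$,*
$$\lim_{t\to\infty}\mathbf P\Big(\frac{L_t-a_t}{d_t}\le y\Big)=\exp\{-\vartheta e^{-y}\},\qquad\text{where }\vartheta=\int_{\mathbb R^d}e^{-\alpha(z)}dz.$$

**Theorem 1.2** (Almost sure asymptotics). *Almost surely,*
$$\limsup_{t\to\infty}\frac{L_t-a_t}{d_t\log\log t}=1,\qquad\liminf_{t\to\infty}\frac{L_t-a_t}{d_t\log\log\log t}=-1.$$

Let $Z_t$ be a site at which $u(t,\cdot)$ is maximal. Let $\Pi$ be a Poisson process on $\mathbb R^d\times\mathbb R$ with intensity $dz\,e^{-y}dy$. For $v>0$ let $\Psi_v$ be the maximum of $y-\alpha(z)/v$ over $\Pi$, and let $\bar Z_v$ be the $z$-coordinate of the maximiser.

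**Theorem 1.3** (Scaling limit and ageing). *As $t\to\infty$:*

(a) *for every $\varepsilon>0$, $\ U(t)^{-1}\sum_{|x-Z_t|\le\varepsilon r_t}u(t,x)\to1$ in probability;*

(b) *the finite-dimensional distributions of $\big((L_{vt}-a_t)/d_t,\ Z_{vt}/r_t\big)_{v>0}$ converge to those of $(\Psi_v,\bar Z_v)_{v>0}$;*

(c) *for $v>1$,*
$$\lim_{\varepsilon\downarrow0}\lim_{t\to\infty}\mathbf P(|Z_{vt}-Z_t|\le\varepsilon r_t)=\int_0^\infty\frac{r^{d-1}\,dr}{\int_0^\infty s^{d-1}\max\{e^{r-s},e^{(r-s)/v}\}\,ds}.$$

All three results rest on the following theorem.

**Theorem 1.4** (Ratio limit theorem). *For every $s\in\mathbb R$, as $E\uparrow\operatorname{ess\,sup}\xi(0)$,*
$$\mathcal N\big(E+s/\theta(E)\big)\big/\mathcal N(E)\to e^{-s}.$$

**Remark 1.** The centring $a_t$ is defined through $\mathcal N$, but the scales are explicit. Under (A), $d_t\sim\sigma(\log t)/(d\log t)$. For constant $\sigma$ we recover the scales of [5], where a stronger form of Theorem 1.3 is proved for that case. Under (B), $d_t\sim|a_t|/(\kappa d\log t)$, and the leading order of $a_t$ follows from (4.1) below. In particular,
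$$r_t\asymp\frac{t}{(\log t)^{1+2/d}}\ \text{ for Bernoulli,}\qquad r_t\asymp\frac{t(\log\log t)^{2/d}}{(\log t)^{1+2/d}}\ \text{ for uniform potentials.}$$
Under (B), $r_t$ is both the distance travelled by the mass and the size of the fluctuations of $\log U(t)$.

**Remark 2.** The condition $d\ge2$ in (B) is essential to our proof. For Bernoulli potentials in $d=1$ the principal eigenvalue is governed by the longest run of zeros, and we do not expect a limit law. We do not treat hard obstacles.

### 1.3. Outline of the proofs

Theorem 1.4 reduces to a statement about the principal eigenvalue $\lambda$ on a torus: given $\lambda\ge E$, the overshoot $\theta(E)(\lambda-E)$ is asymptotically exponential. Section 2 makes this reduction. Section 3 proves the statement under (A), where it suffices to stretch the large values of $Y$.

Under (B) there may be no continuous deformation of the potential, and Section 4 proceeds in two stages. We first show that $-\log\mathbf P(\lambda\ge E)$ has slope $\theta$ over mesoscopic intervals. Otherwise there would be an energy at which the conditioned potential is in equilibrium with a wrong slope. We exclude this by changing the depth of the island if $\beta>0$, and by inserting or deleting part of a lattice layer if $\beta=0$.

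The second stage uses the surface of the island. It contains many sites at which a change of the potential moves $\theta\lambda$ only slightly. The mesoscopic estimate fixes the proportion of upward and downward changes, and an exchangeable pair then yields the exponential law. This stage borrows from Kesten's ratio limit argument [13], Stein's method [19] and the Bernoulli decompositions of [1].

Section 5 returns to the Cauchy problem. We show that the cost of reaching an island at $x$ is $b_t\alpha(x)$ to first order, even though the relevant energies lie inside the spectrum of $H$. The theorems then follow by the point process method of [12].

## 2. Notation and preliminary results

Constants $c,C>0$ may change from line to line. We write $\|\cdot\|$ for the $\ell^2$-norm and $\nabla_i$ for forward differences, and we fix $\Lambda>0$ with $\xi\ge-\Lambda$. For a finite set $D$, let $H_D$ be the restriction of $H$ with zero boundary condition. Let $\lambda(D)$ be its largest eigenvalue and $n(D,E)$ the number of its eigenvalues in $[E,\infty)$.

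If $D$ is a cube or a torus, then
$$\mathbf P(n(D,E)\ge2)\le\mathbf P(\lambda(D)\ge E)^2.\tag{2.1}$$
Indeed, the positive and negative parts of a second eigenfunction have disjoint supports, and each has Rayleigh quotient at least the second eigenvalue. So $\{\lambda(D)\ge E\}$ occurs twice disjointly, and the van den Berg–Kesten–Reimer inequality [2, 16] applies. For laws with infinite support, approximate $\xi$ by finitely-valued variables.

Next, for a cube $Q$ of side $j$,
$$\mathbf P(\lambda(Q)\ge E)\le(j+1)^d\mathcal N(E).\tag{2.2}$$
This follows from interlacing, on packing a large box with nonadjacent copies of $Q$.

We also use the IMS formula: if $\sum_i\chi_i^2=1$, then
$$\langle g,Hg\rangle=\sum_i\langle\chi_ig,H\chi_ig\rangle+\sum_{\text{edges }xy}g(x)g(y)\sum_i(\chi_i(x)-\chi_i(y))^2.\tag{2.3}$$

Let $E_0\uparrow\operatorname{ess\,sup}\xi(0)$, and abbreviate
$$J=J(E_0),\qquad\theta_0=\theta(E_0),\qquad k=\lceil\theta_0\rceil,\qquad\ell=2k^2.$$
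In both classes $J^{1-o(1)}\le\theta_0\le J^{2+o(1)}$; see (4.1) for (B). The *large cubes* are the translates of $\{1,\dots,\ell-1\}^d$ by $\ell\mathbb Z^d$. The *small cubes* have radius $4k$ and are centred at those points of $k\mathbb Z^d$ that have a coordinate divisible by $\ell$.

Apply (2.3) with $\chi_Q$ proportional to $\min\{k,\operatorname{dist}(\cdot,Q^c)\}$, where $Q$ runs over the cubes of both kinds. The map $g\mapsto(\chi_Qg)_Q$ is an isometry. The min-max principle therefore gives, with $\varepsilon_0=C\theta_0^{-2}$,
$$n(D,E+\varepsilon_0)\le\sum_{Q:\,Q\cap D\ne\emptyset}n(Q,E).\tag{2.4}$$
The same holds on the torus $\mathbb T=(\mathbb Z/\ell\mathbb Z)^d$. Let $\lambda=\lambda_1>\lambda_2\ge\cdots$ be the eigenvalues of $H$ on $\mathbb T$. Put
$$I(E)=-\log\mathbf P(\lambda\ge E),\qquad p(E)=\mathbf P(\lambda(Q)\ge E)\ \text{ for a large cube }Q.$$

**Lemma 2.1** (Comparison of volumes). *Both $\ell^d\mathcal N(E)$ and $\mathbf P(\lambda\ge E)$ are at least $p(E)$. Uniformly in $E$ with $p(E)\le\ell^{-2d}$, both $\ell^d\mathcal N(E+\varepsilon_0)$ and $\mathbf P(\lambda\ge E+\varepsilon_0)$ are at most $(1+o(1))p(E)$, and the sum of $\mathbf P(\lambda(Q)\ge E)$ over the small cubes of one period is $o(p(E))$.*

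*Proof.* The lower bounds follow from (2.2) and domain monotonicity. A large cube contains $c(\ell/k)^d$ disjoint copies of a small one. By independence, $\mathbf P(\lambda(Q)\ge E)\le C(k/\ell)^dp(E)$ for small $Q$. There are at most $d(\ell/k)^{d-1}$ small cubes per period, which proves the last claim. By (2.1), $\mathbf En(Q,E)\le(1+o(1))\mathbf P(\lambda(Q)\ge E)$ for every cube. Now take expectations in (2.4). □

**Proposition 2.2** (Exponential overshoot). *We have $I(E_0)\sim J$, and $I(E_0+s/\theta_0)-I(E_0)\to s$ for every $s\in\mathbb R$.*

Since $\varepsilon_0=o(1/\theta_0)$, Theorem 1.4 follows from Lemma 2.1 and Proposition 2.2. The next two sections prove the proposition.

## 3. Unbounded potentials with light tails

Assume (A). Put $\sigma=\sigma(J)$, $M=e^{\sqrt{\log J}}$ and $y_0=J/M$. Then $\sigma=(\log J)^{O(1)}$, and $\sigma(y)\sim\sigma$ uniformly on $[y_0,3J]$.

Call $E$ *close* if $I(E)\sim J$. The function $I$ is continuous at large energies, because $\lambda$ is strictly increasing in each large $Y_x$. By Lemma 2.1 there is therefore a close energy within $\varepsilon_0$ of $E_0$. It suffices to prove that $I(E+s/\theta_0)-I(E)\to s$ for every close $E$.

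*Step 1: the position of $E$.* Let $j=\lceil\sigma^{-1/2}\rceil$. With probability $e^{-J/2}$ we have $Y\ge J/(2j^d)$ on a given cube of side $j$, and then $\lambda\ge q(J/(2j^d))-C\sigma$. Also $\mathbf P(\max Y\ge2J)\le\ell^de^{-2J}$. Hence
$$q(J)-C\sigma\log\log J\le E\le q(2J).\tag{3.1}$$

*Step 2: stretching.* For $|v|\le1/2$, obtain $Y^v$ from $Y$ by multiplying every excess $(Y_x-y_0)_+$ by $1+v$. Let $H^v$ be the corresponding operator. Suppose that $\max Y\le2J$, $\|\phi\|=1$ and $\langle\phi,H\phi\rangle\ge E-\sigma$. We claim that
$$\langle\phi,H^v\phi\rangle=\langle\phi,H\phi\rangle+(1+o(1))\,\sigma\log(1+v).\tag{3.2}$$
By (3.1), $\sum\phi^2(q(2J)-\xi)\le C\sigma\log\log J$, whereas $q(2J)-q(J/\sqrt M)\ge c\sigma\sqrt{\log J}$. So $\phi^2$ gives mass $1-o(1)$ to the set $\{Y>J/\sqrt M\}$. On this set $\partial_vq(Y^v_x)\sim\sigma/(1+v)$. Elsewhere this derivative lies between $0$ and $(1+o(1))\sigma/(1+v)$. This proves (3.2).

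*Step 3: the total excess.* Let $W=\sum_x(Y_x-y_0)_+$, and let $n$ be the number of nonzero terms. For fixed $\eta\in(0,1)$, a union bound and the exponential Markov inequality give
$$\mathbf P(n\ge3M)\le e^{-2J},\qquad\mathbf P(W\ge(1+\eta)J)\le e^{-(1+\eta/4)J}.$$
We claim that $\lambda\ge E$ forces $W\ge(1-\eta)J$. Take a configuration violating this. By (2.3) there is a unit vector $\phi$, supported in a cube $Q$ of at most $\sqrt M$ sites, with $\langle\phi,H\phi\rangle\ge E-CM^{-1/d}=E-o(\sigma)$. By (3.2), every configuration that dominates $Y^{\eta/2}$ on $Q$ has $\lambda\ge E$. Thus
$$I(E)\le y_0\sqrt M+(1+\eta/2)(1-\eta)J,$$
which contradicts $I(E)\sim J$.

*Step 4: conclusion.* Given $\lambda\ge E$, we thus have $W\sim J$ and $n\le3M$ with probability tending to one. The bijection $Y\mapsto Y^v$ multiplies probabilities by the factor $(1+v)^ne^{-vW}$. Taking $v=(s+\eta)/J$ in (3.2) and letting $\eta\downarrow0$, we obtain
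$$I(E+s/\theta_0)\le I(E)+s+o(1)\qquad\text{for all close }E\text{ and all }s\in\mathbb R.\tag{3.3}$$
The energy $E+s/\theta_0$ is again close. This is clear for $s>0$. If it failed for some $s<0$, there would be an intermediate energy $E'$ with $I(E')=I(E)-|s|-1$, contradicting (3.3) at $E'$. Applying (3.3) at $E+s/\theta_0$ with $-s$ gives the reverse inequality. This proves Proposition 2.2 under (A). □

## 4. Bounded potentials

### 4.1. Lifshitz tails and the principal eigenfunction

Assume (B), and write $E_0=-R^{-2}$ with $R\to\infty$. Define
$$S(h)=-\log\mathbf Ee^{h\xi(0)},\qquad\Gamma(h)=\inf_{y>0}\,[y+h|q(y)|]=\inf_{x>0}\,[T(x)+h/x].$$
Both functions are concave and nondecreasing, and $0\le S(h)\le\Gamma(h)\le\Lambda h$. Let $\gamma=\beta/(1+\beta)$. By regular variation and Laplace's method, for each $z>0$,
$$S\big(zR^2T(R^2)\big)\sim\Gamma\big(zR^2T(R^2)\big)\sim T(R^2)\inf_{x>0}[x^\beta+z/x]=c_\beta z^\gamma\,T(R^2).$$
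So $\Gamma$ is regularly varying with index $\gamma$. This is also the Scaling Assumption of Biskup and König, with spatial scale $R$ at time $R^{d+2}T(R^2)$. Their Lifshitz theorem [3, Theorem 1.3] then states that
$$J(-R^{-2})\sim c_{d,\beta}\,R^d\,T(R^2),\tag{4.1}$$
where $c_{d,\beta}\in(0,\infty)$ depends only on $d$ and $\beta$. By Lemma 2.1,
$$I(xE_0)=(x^{-\kappa}+o(1))J\quad\text{locally uniformly in }x>0.\tag{4.2}$$
Note that $J\ge cR^d$ and $\theta_0=\kappa JR^2$, and that $\ell$ is polynomial in $R$.

In this section $E\sim E_0$. *With high probability* (w.h.p.) refers to the conditional law $\mathbf P(\,\cdot\mid\lambda\ge E)$.

Fix $c_0\in(0,1)$ with $2(1+c_0)^{-\kappa}>3/2$. A configuration is *gapped* if $\lambda_2\le-(1+c_0)R^{-2}$. It is *regular* if in addition $\lambda\ge-(1+c_0/2)R^{-2}$. By (2.1) and (4.2),
$$\mathbf P(\text{not gapped})\le e^{-3J/2}.\tag{4.3}$$
So w.h.p. the configuration is regular and $\lambda\sim E_0$.

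Let $\phi>0$ be the normalised principal eigenfunction and $x_0$ a point where it is maximal. Let $\mathsf B$ be the cube of radius $\rho=\lceil R\log^3R\rceil$ around $x_0$. The eigenvalue equation gives
$$\phi(y)\le C_0\phi(x)\quad\text{for }x\sim y,\qquad C_0=2d+\Lambda.\tag{4.4}$$
A set is *$*$-connected* if it is connected by steps of sup-norm one.

**Lemma 4.1** (Shape of the eigenfunction). *For a regular configuration:*

(a) *$\phi\le CR^{-d/2}$ everywhere, and $\phi\le e^{-c\log^2R}$ outside $\mathsf B$;*

(b) *if $\theta_0^{-1}\le\tau\le\phi(x_0)/2$, there is a $*$-connected set of at least $cR^{d-1}$ sites on which $\tau/C_0\le\phi\le\tau$.*

*Proof.* (a) Since $\xi\le0$, we have $\phi\le e^{-s\lambda}e^{s\Delta}\phi$. Take $s=R^2$ for the first bound. For the second, use
$$\phi(x)^2\le\phi(x_0)\phi(x)\le e^{-s\lambda}e^{s\Delta}(x_0,x)+e^{s(\lambda_2-\lambda)}$$
with $s=R^2\log^2R$. For $x\notin\mathsf B$ the heat kernel is at most $Ce^{-c\log^4R}$.

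(b) Let $A\subset\mathsf B$ be the component of $x_0$ in $\{\phi>\tau\}$, and let $g=(\phi-\tau)\mathbf 1_A$. Then $-\Delta g\le-\Delta\phi\le2R^{-2}\phi(x_0)$ on $A$, and $-\Delta g\le0$ elsewhere. With $s=R^2/8$,
$$\tfrac12\phi(x_0)\le g(x_0)\le e^{s\Delta}g(x_0)+\tfrac14\phi(x_0)\le\big(CR^{-d}|A|+\tfrac14\big)\phi(x_0).$$
So $|A|\ge cR^d$. Consider the neighbours of $A$ that lie in the unbounded component of $\mathbb Z^d\setminus A$. They form a $*$-connected set [21], of size at least $|A|^{(d-1)/d}$ by the Loomis–Whitney inequality. The bounds on $\phi$ follow from (4.4). □

### 4.2. Mesoscopic increments

Call a scale $K$ with $1\le K\ll J$ *admissible* if
$$I(E+s/\theta_0)=I(E)+s+o(K)\qquad\text{whenever }E\sim E_0\text{ and }s=O(K).$$
By (4.2), $K$ is admissible if $K/J\to0$ slowly enough.

**Proposition 4.2** (Mesoscopic slope). *Every $K$ with $R^{d-1.05}\le K\ll J$ is admissible.*

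For $\theta\asymp\theta_0$ we write
$$f=\theta(\lambda-E),\qquad\psi=\sqrt\theta\,\phi,\qquad h_x=\psi(x)^2.$$
Using $\phi$ as a test function gives, for any other potential $\xi'$,
$$f(\xi')\ge f(\xi)+\sum_xh_x(\xi'(x)-\xi(x)).\tag{4.5}$$
A *$K'$-equilibrium* is a choice of $E\sim E_0$ and $\theta=(1\pm\delta)\theta_0$, with fixed $\delta\in(0,1/2)$, such that along some sequence $R\to\infty$,
$$\mathbf P(f\ge s)\le e^{-s}\,\mathbf P(f\ge0)\qquad\text{for all }|s|\le K'.\tag{4.6}$$

**Lemma 4.3** (A wrong slope produces an equilibrium). *Let $K'\ge1$. If there is no $K'$-equilibrium, then every $K$ with $K'\ll K\ll J$ is admissible.*

*Proof.* Let $E_1\sim E_0$ and $E_2=E_1+s/\theta_0$, where $K'\ll s\ll J$. It suffices to show that $I(E_2)-I(E_1)\sim s$, since any $O(K)$ is a difference of two numbers of order $K$. Choose $\eta\to0$ so slowly that $E_i=E_0+o(\eta R^{-2})$ for $i=1,2$, and
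$$I(E_0+uR^{-2})=J+\kappa uJ+o(\eta J)\qquad\text{uniformly for }|u|\le\eta.\tag{4.7}$$

Suppose that $I(E_2)-I(E_1)\le(1-2\delta)s$ along a sequence. Take $\theta=(1-\delta)\theta_0$, and minimise the lower semicontinuous function $\Phi(E)=I(E)-\theta E$ over $[E_1,E_0+\eta R^{-2}]$. We have $\Phi(E_2)\le\Phi(E_1)-\delta s$ and $\Phi(E)\ge\Phi(E_1)-\theta(E-E_1)$. So the minimiser is at distance at least $\delta s/\theta$ from the left endpoint. By (4.7), its distance from the right endpoint is at least $\eta R^{-2}/2$. Both distances exceed $K'/\theta$, so (4.6) holds at the minimiser.

If instead $I(E_2)-I(E_1)\ge(1+2\delta)s$, take $\theta=(1+\delta)\theta_0$ and minimise over $[E_0-\eta R^{-2},E_2+K'/\theta]$. To the right of $E_2$ we have $\Phi\ge\Phi(E_2)-K'>\Phi(E_1)$, and (4.7) keeps the minimiser away from the left endpoint. Again (4.6) holds. □

We shall use the following inequality. Fix a set $\Sigma$ and numbers $y_x\ge0$, $y'_x>0$ for $x\in\Sigma$. Let $Y'$ equal $y'$ on $\Sigma$ and $Y$ elsewhere. Since $f$ is increasing and $Y'$ is independent of $Y|_\Sigma$,
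$$\mathbf P\big(Y\ge y\text{ on }\Sigma,\ f(Y')\ge g\big)\le\exp\Big\{\sum_{x\in\Sigma}(y'_x-y_x)\Big\}\mathbf P(f\ge g).\tag{4.8}$$

**Lemma 4.4** (Single sites are nearly optimal). *In a $K'$-equilibrium with $R^{0.1}\le K'\le J$, w.h.p. every site with $\Gamma(h_x)\le K'/2$ satisfies*
$$Y_x+h_x|\xi(x)|\le\Gamma(h_x)+\log^2R.$$

*Proof.* Suppose that $f\ge0$ and the bound fails at $x$. Choose an integer $y'\ge1$ with $y'+h_x|q(y')|\le\Gamma(h_x)+2$. Put
$$y=\lfloor Y_x\wedge2K'\rfloor,\qquad g=\big\lfloor\big(h_x(q(y')-\xi(x))\big)\wedge K'\big\rfloor.$$
Then $|g|\le K'$ and $y-y'+g\ge\log^2R-4$, whether or not a truncation is active. By (4.5), replacing $Y_x$ by $y'$ gives $f\ge g$. For fixed $(x,y,y',g)$, (4.8) and (4.6) bound the probability of this event by $e^{4-\log^2R}\mathbf P(f\ge0)$. There are only polynomially many such quadruples. □

### 4.3. Proof of Proposition 4.2 for $\beta>0$

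Let $K_1\ge R^{d-1.05}$ be admissible and put $K'=K_1R^{-3/4}$. We show that there is no $K'$-equilibrium. By Lemma 4.3, all scales down to $K_1R^{-1/2}$ are then admissible, and a bounded number of repetitions proves the proposition.

Suppose there is such an equilibrium, and take a regular configuration. We claim that the sum of $\Gamma(h_x)$ over the sites with $\log^3R\le\Gamma(h_x)\le K'/2$ exceeds $K_1$.

- If $\Gamma(h_{x_0})>K'/2$, apply Lemma 4.1(b) with $\Gamma(4\theta\tau^2)=K'/2$. By concavity the sum is at least $cK'R^{d-1}\gg K_1$.
- Otherwise all sites satisfy the upper constraint. Concavity and $h_x\le CR^2T(R^2)$ give $\Gamma(h_x)\ge cR^{-2}h_x$, so $\sum_x\Gamma(h_x)\ge cJ$. Sites violating the lower constraint contribute at most $R^{d+o(1)}$. This is $o(J)$ because $\beta>0$.

Choose a set $\Sigma$ of such sites with $\sum_\Sigma\Gamma(h_x)\in[K_1,2K_1]$. Then $|\Sigma|\le2K_1/\log^3R$. Put $p=\theta_0/\theta\ne1$ and $p'=(1+p)/2$. By Lemma 4.4, w.h.p. every $x\in\Sigma$ satisfies
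$$\begin{aligned}Y_x+ph_x|\xi(x)|&=2\big(Y_x+p'h_x|\xi(x)|\big)-\big(Y_x+h_x|\xi(x)|\big)\\&\ge\big(2(p')^\gamma-1-o(1)\big)\Gamma(h_x)\ \ge\ \Gamma(ph_x)+c\,\Gamma(h_x).\end{aligned}$$
The last step uses strict concavity of $z\mapsto z^\gamma$.

Choose integers $y'_x\ge1$ with $y'_x+ph_x|q(y'_x)|\le\Gamma(ph_x)+2$. Put $y_x=\lfloor Y_x\rfloor$ and $g=\lfloor\sum_\Sigma ph_x(q(y'_x)-\xi(x))\rfloor$. Then
$$g=O(K_1),\qquad pf(Y')\ge g,\qquad g+\sum_\Sigma(y_x-y'_x)\ge cK_1.$$
There are $e^{o(K_1)}$ possible values of $(\Sigma,y,y',g)$. Apply (4.8) to $pf=\theta_0(\lambda-E)$ and use that $K_1$ is admissible. This gives $\mathbf P(f\ge0)\le e^{-cK_1+o(K_1)}\mathbf P(f\ge0)$, a contradiction. □

### 4.4. Proof of Proposition 4.2 for $\beta=0$

Now $J=R^{d+o(1)}$, and $S(h)\le\Gamma(h)\le R^{o(1)}$ for $h\le C\theta_0$. By Lemma 4.3 it suffices to exclude a $K'$-equilibrium with $K'=R^{d-1.06}$. Suppose there is one, with $\theta=(1\pm\delta)\theta_0$. By Lemma 4.1(a), sites outside $\mathsf B$ contribute negligibly to all the sums below.

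*Step 1: regularity of $\psi$.* We show that w.h.p.
$$\sum_xh_x|\xi(x)|=o(J),\qquad\tfrac2d\|\nabla\psi\|^2\sim(1\pm\delta)J,\qquad\|\xi\psi\|^2+\|\nabla^2\psi\|^2\le R^{d-1+o(1)}.\tag{4.9}$$
If $\lambda\ge E$ and $\sum\phi^2|\xi|\ge\eta R^{-2}$, then the potential $\xi/2$ has principal eigenvalue at least $E+\eta R^{-2}/2$. Since $T$ is slowly varying, (4.2) also holds for $\xi/2$ with the same $J$. So this event has probability $o(\mathbf P(\lambda\ge E))$, which proves the first claim. The second follows from $\|\nabla\psi\|^2+\sum h|\xi|=\theta|\lambda|$.

Summing the eigenvalue equation over the torus gives
$$\sum|\xi|\psi=|\lambda|\sum\psi\le CR^{-2}\rho^{d/2}\sqrt\theta=R^{d-1+o(1)}.\tag{4.10}$$
Lemma 4.4 gives $\max|\xi|\psi\le R^{o(1)}$, so $\|\xi\psi\|^2\le R^{d-1+o(1)}$. Finally, $\|\nabla^2\psi\|=\|\Delta\psi\|\le|\lambda|\sqrt\theta+\|\xi\psi\|$.

*Step 2: the cost of the island.* Tile the neighbourhood of $\mathsf B$ by blocks of side $n=\lceil R^{1/(10d)}\rceil$, anchored at $x_0$. Let $\underline h$ be the minimum of $h$ on each block, rounded down to a multiple of $1/R$, and let it be zero elsewhere. Let $\bar h_x=\max_{|y-x|\le1}h_y$. We claim that for fixed $p>0$,
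$$\sum_x\big[S(p\bar h_x)-S(p\underline h_x)\big]=o(J).\tag{4.11}$$
Put $\tau=R^{-0.1}$. Test the inequality $-\Delta\psi\le|\lambda|\psi$ against $\psi/(\psi+\tau)$, and use $(\log a-\log b)^2\le(a-b)^2/(ab)$. Together with (4.10), this gives
$$\|\nabla\log(\psi+\tau)\|^2\le R^{d-0.9+o(1)}.$$
So at most $R^{d-0.5+o(1)}$ edges carry a gradient larger than $R^{-0.2}$. At most $R^{d-0.4+o(1)}$ sites lie within sup-distance $2n$ of these edges, and each contributes at most $R^{o(1)}$ to (4.11). At any other site, either $\psi(x)\ge\tau$ and $\bar h_x/\underline h_x=1+O(R^{-0.15})$, or $\bar h_x\le C\tau^2$. By concavity of $S$, such a site contributes at most $R^{-0.15+o(1)}$. This proves (4.11).

With $p=\theta_0/\theta$, we deduce that w.h.p.
$$\sum_xS(\bar h_x)\le J+o(J),\qquad\sum_xS(p\underline h_x)\ge J-o(J).\tag{4.12}$$
For the first bound, note that $\underline h$ has $e^{o(J)}$ possible values. For each fixed value, $\exp\sum[S(\underline h)+\underline h\xi]$ has mean one. By Markov's inequality, w.h.p. $\sum[S(\underline h)+\underline h\xi]\le J+o(J)$. Now use (4.9) and (4.11).

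For the second bound, every deterministic unit vector $g$ satisfies
$$\exp\Big\{-\theta_0\|\nabla g\|^2-\sum S(\theta_0g^2)\Big\}\le\mathbf Ee^{\theta_0\lambda}=e^{-(\kappa+1+o(1))J}.$$
The equality follows from (4.2) and $\min_x(\kappa x+x^{-\kappa})=\kappa+1$. As this holds for all $g$, we may take $g=\phi$. Then use $\theta_0\|\nabla\phi\|^2\sim\kappa J$ and (4.11).

*Step 3: inserting or deleting part of a layer.* Put the origin at $x_0$. By (4.9) we can label the axes so that
$$\pm\big(2\|\nabla_1\psi\|^2-J\big)\ge(\delta-o(1))J.\tag{4.13}$$
Let $w=\lfloor R^{0.9}\rfloor$ and $b=\lfloor R^{0.2}\rfloor$. For integers $|j|,|j'|\le2\rho$ define
$$W=\{x:\ j\le x_1\le4\rho,\ \ j'\le x_2<j'+w,\ \ |x_i|\le4\rho\text{ for }i\ge3\}.$$
Let $F$ and $F'$ be its faces $x_1=j$ and $x_1=4\rho$.

Define $\xi_\pm=\xi$ off $W$ and $\xi_\pm(x)=\xi(x\mp e_1)$ on $W$, with one exception. On $F$ for the sign $+$, and on $F'$ for the sign $-$, we use fresh independent copies of the potential. For a fixed set $W$, the field $\xi_\pm$ has the law of $\xi$, and $\xi_-$ is independent of $\xi|_F$.

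Let $\chi(x)$ be the average of $\mathbf 1_W$ over the cube of radius $b$ around $x$. Our test function is
$$\psi_\pm(x)=(1-\chi(x))\psi(x)+\chi(x)\psi(x\mp e_1).$$
Since $\|\psi_\pm-\psi\|\le\|\nabla\psi\|$, we have $\|\psi_\pm\|^2=\theta(1+O(1/R))$. Let $\mathcal Q_\pm$ be $\langle\psi_\pm,(\Delta+\xi_\pm-\lambda)\psi_\pm\rangle$ with the fresh potential values left out.

Write $[\![V]\!]=w^{-1}\sum_{j,j'}V$. We claim that
$$[\![\mathcal Q_\pm]\!]\ge\pm2\|\nabla_1\psi\|^2-o(J).\tag{4.14}$$
Let $\mathcal Z$ be the set of sites within sup-distance $b+2$ of both $W$ and its complement. For $x\in\mathsf B$ and its neighbours,
$$[\![\mathbf 1_F(x)]\!]=1,\qquad[\![\chi(x)]\!]=x_1+2\rho+1,\qquad[\![\mathbf 1_{\mathcal Z}(x)]\!]\le C\rho b/w=R^{0.3+o(1)}.\tag{4.15}$$
Let $\zeta=-\sum_i(\nabla_i\psi)^2-\lambda\psi^2$, so that $\sum\zeta=\sum h|\xi|$. Let $g_1(x)$ and $g_2(x)$ be the largest absolute first and second differences of $\psi$ within distance $2$ of $x$. By the product rule,
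$$\nabla_i\psi_\pm=(1-\chi)\nabla_i\psi+\chi\,\nabla_i\psi(\cdot\mp e_1)\mp\nabla_i\chi\,\big(\nabla_1\psi+O(g_2)\big),$$
and $|\nabla_i\chi|\le b^{-1}\mathbf 1_{\mathcal Z}$. Square this, using convexity for the first two terms. Note also that
$$\psi_\pm^2=(1-\chi)\psi^2+\chi\,\psi(\cdot\mp e_1)^2+O(\mathbf 1_{\mathcal Z}g_1^2),\qquad|\lambda|\le b^{-2}.$$
In the potential term, each retained value $\xi(x)$ is multiplied by $\psi(x)^2$ if $x\notin\mathcal Z$. If $x\in\mathcal Z$, it is multiplied by the square of a convex combination of $\psi(x)$ and $\psi(x\pm e_1)$, which is $\psi(x)^2+O(\psi g_1)$ by (4.4). Discarding values of $\xi$ only increases the form. Altogether,
$$\mathcal Q_\pm\ge\sum_x\big[\chi(x\pm e_1)-\chi(x)\big]\zeta(x)\pm2\sum_{x,i}\nabla_i\chi\,\nabla_1\psi\,\nabla_i\psi-C\sum_{\mathcal Z}\big(b^{-2}g_1^2+g_1g_2+|\xi|\psi g_1\big).$$
Apply $[\![\cdot]\!]$ and use (4.15). The first term gives $\pm\sum\zeta=o(J)$, and the second gives $\pm2\|\nabla_1\psi\|^2$. By (4.9) and Cauchy–Schwarz, the third is at most $R^{0.3+o(1)}(R^{d-0.4}+R^{d-0.5})=o(J)$. This proves (4.14).

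*Step 4: the contradiction.* Put $g_0=c\delta Jw\rho^{-2}$ with small $c$. Both $g_0$ and $|F|$ equal $R^{d-1.1+o(1)}$, so $K'/R\ll g_0\ll K'$. By (4.9) and (4.12)–(4.15), w.h.p. some pair $(j,j')$ satisfies, according to the sign,
$$\mathcal Q_+-V_+\ge2g_0,\qquad\text{where }V_+=\sum_FS(\bar h),$$
or
$$\mathcal Q_-+V_-\ge2g_0,\qquad\text{where }V_-=\sum_F\big[S(p\underline h)+p\underline h\xi\big].$$
In both cases $V_\pm\le|F|R^{o(1)}\ll K'$.

Fix $x_0$, the labelling of the axes, $j$, $j'$, the profile $\underline h|_F$ and the integer $v=\lfloor V_-\vee0\rfloor$. The face $F$ meets at most $C|F|n^{1-d}$ blocks, so there are $e^{o(g_0)}$ choices. One choice is realised on an event $A\subset\{f\ge0\}$ with
$$\mathbf P(A)\ge e^{-o(g_0)}\mathbf P(f\ge0).\tag{4.16}$$

For the sign $-$, the fresh values lie far outside $\mathsf B$, and the test function $\psi_-$ gives $f(\xi_-)\ge g_0-v$ on $A$. For the fixed profile, $\mathbf Ee^{V_-}=1$, and $V_-$ is independent of $\xi_-$. By (4.6),
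$$\mathbf P(A)\le e^{-v}\,\mathbf P(f\ge g_0-v)\le e^{-g_0}\mathbf P(f\ge0),$$
which contradicts (4.16).

For the sign $+$, let $\Xi=\sum_F\bar h|\xi_+|$. Given $\xi$, the variable $e^{V_+-\Xi}$ has mean one, and the event $\{\Xi\le V_++1\}$ contributes at least $1-1/e$ of this mean. On the intersection of that event with $A$, the test function $\psi_+$ gives $f(\xi_+)\ge g_0+V_+-\Xi$, and the right side lies in $[0,K']$. Therefore
$$(1-1/e)\,e^{g_0}\,\mathbf P(A)\le\mathbf E\big[e^{f\wedge K'};f\ge0\big]\le(1+K')\,\mathbf P(f\ge0),$$
by (4.6). This again contradicts (4.16). □

### 4.5. Flips on the surface of the island

From now on $\theta=\theta_0$. To *flip* a site $y$ is to replace the uniform variable $e^{-Y_y}$ by $1-e^{-Y_y}$. This is a measure preserving involution.

Since $\xi(0)$ is nonconstant, there are $p_0\in(0,1/2)$ and $b_0>0$ with the following property. Call a site *high* if $e^{-Y}\le p_0$ and *low* if $e^{-Y}\ge1-p_0$. Then the potential at any high site exceeds that at any low site by at least $b_0$.

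Call $y$ *active* if $y_1$ is even, $y$ is high or low, and $y+e_1$ is low. Flipping active sites does not change the set of active sites. For active $y$, let $v_y$ and $D_y$ be the changes in $\xi(y)$ and in $f$ caused by flipping $y$. They have the same sign, and $b_0\le|v_y|\le\Lambda$. Sums over $y$ run over active sites.

Let $\pi$ be the projection onto the active sites. As $\xi(y+e_1)\le-b_0$ for active $y$, we have $\pi\le C(-H)$ as quadratic forms. For a regular configuration, $\lambda-\lambda_i\asymp R^{-2}-\lambda_i$ for $i\ge2$. Hence $\mathcal A=\lambda-H+R^{-2}\phi\phi^{\mathsf T}$ is comparable to $R^{-2}-H$, and $G=\mathcal A^{-1}$ satisfies
$$\|\pi G\pi\|\le C,\qquad\|\pi G\|\le CR.\tag{4.17}$$

Put $m=\lceil R^{d-1.05}\rceil$. Let $\mathcal G$ be the event that $f\ge0$ and every configuration within $m+1$ flips is gapped. By (4.3) and a union bound, $\mathcal G$ holds w.h.p. A *chain* is a sequence of at most $m$ flips of active sites, starting in $\mathcal G$, that all change $f$ in the same direction and each by at most $1$. All configurations on a chain are regular.

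**Lemma 4.5** (Effect of one flip). *Consider a configuration on a chain, and an active $y$ with $\min\{h_y,|D_y|\}=O(1)$. Then $|D_y|\asymp h_y$ and*
$$h_y/D_y=1/v_y-G(y,y)+O(1/J).$$

*Proof.* Mark by $+$ and $-$ the higher and the lower of the two configurations related by the flip. By (4.5), $|v_y|h^-_y\le|D_y|\le|v_y|h^+_y$. Whichever of the two is the given one, it follows that $h_y^-=O(1)$ and $\lambda^-\ge-(1+o(1))R^{-2}$. We have
$$\phi^-=-|v_y|\,\phi^-(y)\,(\lambda^--H^+)^{-1}\mathbf 1_y.$$
Expand the resolvent in the eigenfunctions $\phi_i^+$ of $H^+$. The gap and $\pi\le C(-H^+)$ give $\sum_{i\ge2}\phi_i^+(y)^2/(\lambda^--\lambda_i^+)\le C$. With squared denominators this sum is at most $CR^2$.

Evaluating the identity at $y$ gives $h_y^+/|D_y|\in[1/|v_y|,\,1/|v_y|+C]$. Taking norms gives $1=v_y^2h_y^-h_y^+/D_y^2+O(1/J)$. So $h_y^-\asymp h_y^+\asymp|D_y|=O(1)$.

The equation for a rank one perturbation of the given configuration is
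$$\frac1{v_y}=\frac{h_y}{D_y}+\sum_{i\ge2}\frac{\phi_i(y)^2}{\lambda+D_y/\theta-\lambda_i}.$$
Since $R^2/\theta=O(1/J)$, the sum equals $G(y,y)+O(1/J)$. □

**Lemma 4.6** (Stability along chains). *Let $\omega$ be Lipschitz with compact support in $[-1,1]\setminus\{0\}$, and put $N_\omega=\sum_y\omega(D_y)^2$. Along any chain, $\sqrt{N_\omega}$ changes by at most $C_\omega\sqrt m$.*

*Proof.* Let $\xi\le\xi'$ be two configurations on the chain. Then $\langle\psi,(\lambda'-H')\psi\rangle\le\theta(\lambda'-\lambda)\le m$. Since $\langle\phi,\phi'\rangle\ge0$, the component of $\psi-\psi'$ along $\phi'$ is no longer than its orthogonal component. The gap therefore gives $\langle\psi-\psi',\mathcal A'(\psi-\psi')\rangle\le Cm$, and so
$$\|\pi(\psi-\psi')\|^2\le Cm.$$
Next,
$$G-G'=(\lambda'-\lambda)GG'+G\big[\xi-\xi'+R^{-2}(\phi'\phi'^{\mathsf T}-\phi\phi^{\mathsf T})\big]G'.$$
Multiply by $\pi$ on both sides and use (4.17). The first term has norm at most $Cm/J$. The second has rank at most $m+2$ and bounded norm, so its squared Hilbert–Schmidt norm is at most $Cm$.

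Let $y$ be an unflipped site with $\omega(D_y)\ne0$ or $\omega(D'_y)\ne0$. By Lemmas 4.5 and 4.1(a), there are at most $2|\mathsf B|$ such sites. For each of them,
$$|\omega(D_y)-\omega(D'_y)|\le C\big(|\psi(y)-\psi'(y)|+|G(y,y)-G'(y,y)|+1/J\big).$$
This is trivial if $|\psi(y)-\psi'(y)|\ge1$, and otherwise Lemma 4.5 applies to both configurations. Sum the squares and add the at most $m$ flipped sites:
$$\sum_y|\omega(D_y)-\omega(D_y')|^2\le Cm+C|\mathsf B|(m/J)^2\le Cm.$$
The triangle inequality in $\ell^2$ completes the proof. □

**Lemma 4.7** (Many small flips). *For every $a_0\in(0,1)$ there is $a_1>0$ such that w.h.p. at least $R^{d-1.01}$ active sites satisfy $2a_1\le|D_y|\le a_0/2$.*

*Proof.* Fix a large integer $r$ and a small $a>0$. Tile the neighbourhood of $\mathsf B$ by cubes of side $r$, anchored at $x_0$. Apply Lemma 4.1(b) with $\theta\tau^2=aC_0^{-2dr}$. By (4.4) we obtain a $*$-connected family of $2n$ cubes, where $n=\lceil R^{d-1.01}\rceil$, on which $c_ra\le h\le a$.

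Suppose that $n$ of these cubes contain no pair $y,y+e_1$ with $y$ active. There are at most $\ell^{2d}C^n$ choices of such a subfamily, with $C$ independent of $r$. For a fixed choice, the absence of pairs has probability at most $e^{-c_1r^dn}$, where $c_1>0$ depends only on $p_0$.

Lower the potential to $-\Lambda$ on these cubes. The resulting configuration is independent of the original values there, and by (4.5) it has $f\ge-\Lambda ar^dn$. By monotonicity and Proposition 4.2, the total probability is at most
$$\ell^{2d}\,C^n\,e^{-c_1r^dn}\,e^{2\Lambda ar^dn}\,\mathbf P(f\ge0).$$
This is $o(\mathbf P(f\ge0))$ if $a<c_1/(4\Lambda)$ and $r$ is large. So w.h.p. there are $n$ active sites with $c_ra\le h_y\le a$. Apply Lemma 4.5, taking $a$ small enough. □

Given $a_0$, fix an even Lipschitz function $\omega$ that is supported in $\{a_1\le|D|\le a_0\}$ and equals $1$ on $\{2a_1\le|D|\le a_0/2\}$. Put $N=N_\omega$, so that $N\ge R^{d-1.01}$ w.h.p.

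**Lemma 4.8** (Balance of upward and downward flips). *For every continuous $F$ on $[-1,1]\setminus\{0\}$, w.h.p.*
$$\sum_y\omega(D_y)^2\big[e^{D_y}F(D_y)-F(-D_y)\big]=o(N).$$

*Proof.* Let $\tilde\omega$ be Lipschitz and supported in $[a,a+\varepsilon]\subset[-1,1]\setminus\{0\}$. Put $N^\pm=\sum_y\tilde\omega(\pm D_y)^2$. We first show that w.h.p.
$$N^+\le e^{-a+\varepsilon}N^-+R^{d-1.03}.\tag{4.18}$$
Let $A$ be the part of $\mathcal G$ on which this fails. Starting in $A$, perform $m$ flips, each time choosing the site $y$ with probability $\tilde\omega(D_y)^2/N^+$. This produces a chain, which ends in $\{f\ge ma\}$.

Write $N_i^\pm$ for the counts after $i$ flips. Since $m\ll R^{d-1.03}$, Lemma 4.6 gives $N^+_{i-1}>0$ and $N^+_{i-1}\ge e^{-a+\varepsilon/2}N^-_i$ for all $i$. The probability of a given sequence of flips is thus at most $e^{m(a-\varepsilon/2)}$ times the probability of retracing it backwards with the weights $\tilde\omega(-D_y)^2/N^-$. From any endpoint, these backward probabilities sum to at most one. Flips preserve $\mathbf P$, so Proposition 4.2 yields
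$$\mathbf P(A)\le e^{m(a-\varepsilon/2)}\,\mathbf P(f\ge ma)=e^{-\varepsilon m/2+o(m)}\,\mathbf P(f\ge0).$$
This proves (4.18).

Write $\omega^2$ as a finite sum of squares of such functions $\tilde\omega$, and let $\varepsilon\downarrow0$. For $F\ge0$ this shows that the sum in the lemma is at most $o(N)$. Replacing $F(D)$ by $e^{-D}F(-D)$ changes the sign of the sum and gives the lower bound. The general case follows by linearity. □

### 4.6. Proof of Proposition 2.2 under (B)

Take $F(D)=1/(2D)$ and $F=\mathbf 1_{(0,1]}$ in Lemma 4.8. We find that w.h.p.
$$\frac1N\sum_y\frac{\omega(D_y)^2}{D_y}=-\frac12+O(a_0),\qquad\frac1N\sum_{y:\,D_y>0}\omega(D_y)^2\ge\frac14.\tag{4.19}$$
Let $N^y$ be the value of $N$ after flipping $y$. Put $w_y=\omega(D_y)^2/\max\{N,N^y\}$, with $0/0=0$. Then $\sum_yw_y\le1$ always. Flipping $y$ preserves $w_y$ and $f+D_y/2$, and it reverses the sign of $D_y$. By Lemma 4.6, w.h.p. $w_y=(1+o(1))\omega(D_y)^2/N$ uniformly in $y$.

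Let $g$ be smooth and vanish on $(-\infty,0]$, with $g'$ compactly supported in $(0,\infty)$. The symmetry gives
$$\mathbf E\sum_yw_y\,\frac{g(f+D_y/2)}{D_y}=0.$$
For small $a_0$ the sum vanishes unless $f\ge0$, and it is bounded by $\|g\|_\infty/a_1$. By Taylor's formula and (4.19), it equals $\frac12(g'(f)-g(f))+O(a_0)$ w.h.p. Since $a_0$ is arbitrary,
$$\mathbf E\big[g'(f)-g(f)\,\big|\,f\ge0\big]\to0.$$
Any subsequential limit $\Theta(u)$ of $\mathbf P(f\ge u\mid f\ge0)$ therefore satisfies $\Theta'=-\Theta$ on $(0,\infty)$ in the sense of distributions. So $\Theta(u)=c'e^{-u}$ for some $c'\ge0$.

To see that $c'>0$, use the symmetry again:
$$\mathbf P(f\ge a_1)\ge\mathbf E\sum_yw_y\mathbf 1\{D_y<0,\ f+D_y\ge0\}=\mathbf E\sum_yw_y\mathbf 1\{D_y>0,\ f\ge0\}.$$
By (4.19), the right side is at least $\frac15\mathbf P(f\ge0)$ for large $R$.

Hence $\mathbf P(f\ge u+s)/\mathbf P(f\ge u)\to e^{-s}$ whenever $u>0$ and $u+s>0$. Choose $u=|s|+1$ and $E=E_0-u/\theta_0$. This completes the proof of Proposition 2.2, and hence of Theorem 1.4. □

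## 5. Asymptotics of the solution

We treat both classes together, using the cubes of Section 2 with $E_0=a_t$. Then $J\sim d\log t$ and $\theta_0\sim1/d_t$, and the cubes have diameter $(\log t)^{O(1)}$. For a cube $Q$ put
$$z_Q=\frac{\text{centre of }Q}{r_t},\qquad y_Q=\frac{\lambda(Q)-a_t}{d_t}.$$
We have $\theta(E)\sim1/d_t$ whenever $J(E)\sim J$, and $\theta(E)\ge(1-o(1))/d_t$ for all $E\ge a_t$. Iterating Theorem 1.4 therefore gives
$$r_t^d\,\mathcal N(a_t+yd_t)=e^{-y+o(1+|y|)}\qquad\text{uniformly for }|y|\le\sqrt{\log t}.\tag{5.1}$$
The upper bound in (5.1) holds uniformly for all larger $y$ as well.

### 5.1. The cost of travel

Let $\varrho(x,y)=b_t|x-y|$ under (A), and $\varrho=\varrho_0$ under (B). In both cases $\varrho$ satisfies the triangle inequality, and $\varrho(x,y)\le Cb_t|x-y|$. Under (A), (3.1) gives $a_t\sim q(CJ)$ for every fixed $C$, and $\log a_t\sim b_t$.

Put $B=\{|x|\le t^2\}$ and $E_-=a_t-d_t\sqrt{\log t}$. For $E>\lambda(D)$ let $G_{D,E}=(E-H_D)^{-1}$. Its kernel is the sum, over nearest neighbour paths in $D$, of the products of the weights $(E+2d-\xi(\cdot))^{-1}$ along the path.

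**Lemma 5.1** (Decay of the Green function). *Let $\varepsilon\in(0,1/4]$. For large $t$, the following holds on an event $\mathcal E_t$ of probability at least $1-1/t$. For all $D\subset B$, all $E\ge\max\{\lambda(D)+1/t,E_-\}$ and all $x,z\in D$,*
$$G_{D,E}(x,z)\le\exp\{-(1-\varepsilon)\varrho(x,z)+\sqrt t\},\qquad\varrho(x,z)\ge cb_t|x-z|-\sqrt t.$$

*Proof.* The second bound is trivial under (A). Under (B) it follows from Markov's inequality, because the walk visits at least $|x-z|$ distinct sites before $\tau_z$, and so
$$\mathbf Ee^{-\varrho(x,z)}\le\Big(\mathbf E\frac{2d}{2d+|\xi(0)|}\Big)^{|x-z|}.$$

For the first bound, put $s_j=\lceil\log t\rceil^{4j}$ and $n=\lceil\sqrt{\log t}\rceil$, so that $s_{n+1}=\exp\{(\log t)^{1/2+o(1)}\}$. Around each $x\in B$ consider the shells $\{s_j<|\cdot-x|\le s_{j+1}\}$ for $1\le j\le n$.

- Under (A), put $\eta=\min\{\sigma,1\}$, and call a shell *good* if $Y\le y_0$ on it. Here $\sigma$ and $y_0$ are as in Section 3.
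- Under (B), put $\eta=2|a_t|$, and call a shell *good* if its principal eigenvalue is at most $-2\eta/\varepsilon$.

In both cases $\eta\ge(\log t)^{-1-o(1)}$. A shell fails to be good with probability at most $\exp\{-(\log t)^{3/4}\}$; under (B) this follows from (2.2) and (4.1). The shells around $x$ are independent. So, outside an event of probability $o(1/t)$, every $x\in B$ has a good shell.

Let $A$ be the intersection of $D$ with a good shell. We claim that for $w,y\in A$ with $|w-y|\ge\log^2t$,
$$G_{A,E}(w,y)\le t\exp\{-(1-\varepsilon)\varrho(w,y)-|w-y|/\log^2t\}.\tag{5.2}$$

Under (A), choose a large constant $K$. By a union bound, outside an event of probability $o(1/t)$, every self-avoiding path in $B$ of length $l\ge\log^2t$ contains at least $(1-\varepsilon/2)l$ sites with $\xi\le K$. By (3.1), all weights in $A$ are at most $1/(2d+\eta)$. At sites with $\xi\le K$ they are smaller by a further factor $C/a_t$. Thus $G_{A,E}(w,y)\le\eta^{-1}(C/a_t)^{(1-\varepsilon/2)|w-y|}$, which implies (5.2).

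Under (B), we have $E\ge-\eta=(1-\varepsilon)\eta+\varepsilon(\eta-2\eta/\varepsilon)$. As a Laplace transform, the Green function is decreasing and log-convex in the energy. Hence
$$G_{A,E}(w,y)\le G_{A,\eta}(w,y)^{1-\varepsilon}\,G_{A,\eta-2\eta/\varepsilon}(w,y)^{\varepsilon}.$$
The last Green function is at most $1/\eta$, since the shell is good. Moreover $G_{A,\eta}(w,y)\le\eta^{-1}e^{-\varrho_\eta(w,y)}$ and $\varrho_\eta(w,y)\ge\varrho(w,y)+c\eta|w-y|$. This proves (5.2).

Now fix $z$, and put $\mathcal M(x)=G_{D,E}(x,z)e^{(1-\varepsilon)\varrho(x,z)}$. Suppose that $|x-z|>s_{n+1}$, and let the $j$th shell around $x$ be good. Split each path from $x$ to $z$ at its first exit from the outer ball, and at its last visit to the inner ball before that exit. Bound the first piece by $G_{D,E}\le t$ and the middle piece by (5.2). The triangle inequality gives
$$\mathcal M(x)\le t^C\exp\{Cb_ts_j-\tfrac12s_j\log^2t\}\max_D\mathcal M\le\tfrac12\max_D\mathcal M.$$
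So $\mathcal M$ attains its maximum within distance $s_{n+1}$ of $z$. There it is at most $te^{Cb_ts_{n+1}}\le e^{\sqrt t}$. □

**Proposition 5.2** (Variational bounds). *Let $\varepsilon\in(0,1/4]$. There is an almost surely finite $t_0$ such that the following holds on $\mathcal E_t$, for $t\ge t_0$ and $v\in[\varepsilon,1/\varepsilon]$. The mass of $u(vt,\cdot)$ outside $B$ is at most $e^{-t^2}$. For $x\in B$,*
$$\frac{\log u(vt,x)-vta_t}{td_t}\le\varepsilon+\max\Big\{-v\sqrt{\log t},\ \sup_Q\big[vy_Q-(1-2\varepsilon)\alpha(z_Q)-c|x/r_t-z_Q|\big]\Big\},$$
*with $c>0$ independent of $\varepsilon$. Moreover,*
$$\frac{\log U(vt)-vta_t}{td_t}\ge-\varepsilon+\max_{|z_Q|\le\sqrt{\log t}}\big[vy_Q-(1+\varepsilon)\alpha(z_Q)\big].$$

*Proof.* Almost surely, $\max_{|x|\le n}\xi(x)\le q(C\log n)\le\log n$ for large $n$. By the Poisson tail of the number of jumps, paths that leave $B$ before time $vt$ contribute at most $e^{-t^2}$.

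Classify the other paths by a cube $Q$ of largest eigenvalue among those they visit, and by a visited site $z\in Q$. Such a path stays in the set $D$ of those sites of $B$ that lie in no cube of larger eigenvalue. By (2.4), $\lambda(D)\le\lambda(Q)+\varepsilon_0$. Put $E=\max\{\lambda(Q)+\varepsilon_0+1/t,E_-\}$. Apply the strong Markov property at the first visit to $z$, and at the first subsequent visit to $x$. These paths contribute to $u(vt,x)$ at most
$$e^{vtE}\,\frac{G_{D,E}(0,z)}{G_{D,E}(z,z)}\,\frac{G_{D,E}(z,x)}{G_{D,E}(x,x)}.$$
The denominators are at least $1/t$, and there are polynomially many pairs $(Q,z)$. Since $t\varepsilon_0+\sqrt t=o(td_t)$ and $td_t=b_tr_t$, the upper bound follows from Lemma 5.1 and, under (B), from (1.1).

For the lower bound, let $z$ maximise the principal eigenfunction of $Q$. Then $\mathbb E_z\exp\int_0^s\xi(X_u)du\ge e^{s\lambda(Q)}$ for all $s$. Therefore
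$$U(vt)\ge e^{vt\lambda(Q)}\,\mathbb E_0\Big[\exp\int_0^{\tau_z}(\xi(X_s)-\lambda(Q))\,ds;\ \tau_z\le vt\Big].$$
Note that $|z|=o(t)$. Under (A) we have $\xi-\lambda(Q)\ge-3a_t$, and a single shortest path contributes at least $\frac12(2d+3a_t)^{-|z|}$ to the expectation. Under (B) the expectation is at least $e^{-\varrho_\mu(0,z)}-e^{-\mu vt}\ge\frac12e^{-\varrho_\mu(0,z)}$, for any fixed $\mu>0$. The infimum formula for $\alpha_\mu$ shows that $\alpha_\mu\downarrow\alpha$ as $\mu\downarrow0$. Choose $\mu$ small and apply (1.1). □

### 5.2. Weak asymptotics

*Proof of Theorems 1.1 and 1.3.* The large cubes are independent. By Lemma 2.1 and (5.1), each satisfies $\mathbf P(y_Q\ge y)\sim(\ell/r_t)^de^{-y}$, and the small cubes are negligible. Hence the point process $\{(z_Q,y_Q)\}$ converges in law to $\Pi$ on $\mathbb R^d\times(-\infty,\infty]$.

Fix $b>0$ and $y\in\mathbb R$. By (2.2) and (5.1), the expected number of cubes with $y_Q-b\alpha(z_Q)\ge y$ and $|z_Q|>K$ tends to zero as $K\to\infty$, uniformly in large $t$. So the points in each such region converge in law as finite configurations.

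For each $v$, the maximiser defining $\Psi_v$ is almost surely unique, and there is a positive gap to the second largest value. Let $t\to\infty$ and then $\varepsilon\downarrow0$ in Proposition 5.2. If $Q_v$ maximises $y_Q-\alpha(z_Q)/v$, we obtain
$$\frac{L_{vt}-a_t}{d_t}-\Big[y_{Q_v}-\frac{\alpha(z_{Q_v})}v\Big]\to0\quad\text{in probability}.$$
The gap and the term $c|x/r_t-z_Q|$ also show that, for every $\eta>0$, the sites with $|x/r_t-z_{Q_v}|>\eta$ together carry a fraction of $U(vt)$ smaller than any power of $t$, with probability tending to one. The site $Z_{vt}$ carries a fraction at least $1/(2|B|)$, so it is not among them. This proves parts (a) and (b) of Theorem 1.3. Theorem 1.1 follows, because $\mathbf P(\Psi_1\le y)=\exp\{-\vartheta e^{-y}\}$.

The limit in (c) is $\mathbf P(\bar Z_v=\bar Z_1)$. A point $(z,y)$ wins at both times if a region of intensity $e^{-y}V(z)$ is empty, where
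$$V(z)=\int\max\big\{e^{\alpha(z)-\alpha(z')},\,e^{(\alpha(z)-\alpha(z'))/v}\big\}\,dz'.$$
The probability is thus $\iint e^{-y}\exp\{-e^{-y}V(z)\}\,dy\,dz=\int V(z)^{-1}dz$. Polar coordinates for the norm $\alpha$ give the stated formula. □

### 5.3. Almost sure asymptotics

*Proof of Theorem 1.2.* Use Proposition 5.2 with $\varepsilon=1/4$. Almost surely, $\mathcal E_t$ holds eventually along each of the sequences below. By (5.1), $a_s=a_t+O(d_t)$ and $d_s\sim d_t$ for $s\in[t,2t]$. Hence, for such $s$,
$$\max_{|z_Q|\le1}y_Q-C\le\frac{L_s-a_s}{d_t}\le C+\max\Big\{-\sqrt{\log t},\ \sup_Q\big[y_Q-\tfrac14\alpha(z_Q)\big]\Big\}.\tag{5.3}$$
Fix $\eta\in(0,1)$. All probabilities below are estimated using (2.2), Lemma 2.1 and (5.1).

*The limsup.* For $t=2^n$, the supremum on the right of (5.3) exceeds $(1+\eta)\log\log t$ with probability at most $n^{-1-\eta/2}$, which is summable. For $t=4^n$, some large cube with $\frac12\le|z_Q|\le1$ has $y_Q\ge(1-\eta)\log\log t$ with probability at least $n^{-1+\eta/2}$. The latter events are independent for large $n$. The two Borel–Cantelli lemmas show that the limsup equals $1$.

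*The liminf.* For $t=2^n$, the maximum on the left of (5.3) is below $-(1+\eta)\log\log\log t$ with probability at most $\exp\{-(\log n)^{1+\eta/2}\}$. This is summable, so the liminf is at least $-1$.

For the converse, take $t=e^{n^2}$ and consider the events
$$A_Q=\big\{y_Q-\tfrac14\alpha(z_Q)\ge-(1-\eta)\log\log\log t\big\}.$$
The total probability of those with $|z_Q|\notin[1/\log t,\log t]$ is summable in $n$. The remaining cubes occupy disjoint regions for different large $n$. The events $A_Q$ are increasing, so by Harris's inequality none of the remaining ones occurs with probability at least
$$\exp\Big\{-2\sum_Q\mathbf P(A_Q)\Big\}\ge\exp\{-(\log n)^{1-\eta/2}\}.$$
This is not summable. Hence, infinitely often, no $A_Q$ occurs, and (5.3) shows that the liminf is at most $-(1-\eta)$. □
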